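\documentclass[oneside,11pt]{amsart}
\usepackage[a4paper,width=170mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial}
\newcommand{\vare}{\varepsilon}
\newcommand{\Hc}{\dot H^{1/2}}
\newcommand{\HH}{\mathbf H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Unconditional uniqueness for the cubic NLS]
{Unconditional uniqueness for the cubic nonlinear Schr\"odinger equation in $L^\infty_t\dot H^{\frac12}(\R^3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

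\begin{abstract}
Luo and Zheng recently proved unconditional uniqueness for the cubic nonlinear Schr\"odinger equation (NLS) in $C_t\Hc(\R^3)$. We remove the continuity assumption: for both signs of the nonlinearity and data of any size, every distributional solution in $L^\infty_t\Hc(\R^3)$ is the strong solution. The main difficulty is that, in the focusing case, one has to exclude finite-time blow-up with bounded critical norm for data with neither symmetry nor finite energy. We do this by splitting off a part of the solution that is Gevrey regular in time and almost conserves energy, and by proving a nonradial Liouville theorem. The result is sharp on the Besov scale, since focusing solutions are not unique in $C_t\dot B^{1/2}_{2,q}$ for any $q>2$.
\end{abstract}

\maketitle

\section{Introduction}
We consider the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
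(i\pt_t+\Delta)u=F(u):=\mu|u|^2u,\qquad \mu=\pm1,
\end{equation}
on $\R^3$. It is defocusing for $\mu=1$ and focusing for $\mu=-1$. The critical Sobolev space for the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ is $\Hc(\R^3)$. By Cazenave and Weissler \cite{CW}, every datum in this space generates a local \emph{strong solution}, that is, a solution $u\in C_t\Hc$ for which $|D|^{1/2}u$ lies in all admissible Strichartz spaces on compact time intervals. However, since $\Hc\subset L^3$, the equation makes sense in distributions as soon as $u\in L^\infty_t\Hc$. Such a solution has a unique weakly continuous representative, which we always use. We ask whether it must be the strong solution.

The study of such \emph{unconditional uniqueness} questions goes back to Kato \cite{Kato}. Furioli and Terraneo \cite{FT} and Han and Fang \cite{HF} extended his results by estimating differences of solutions in spaces of negative order. This covers \eqref{nls} in $\dot H^s$ for $1/2<s<1$. The critical case was settled by Luo and Zheng \cite{LZ} in the class $C_t\Hc(\R^3)$, by means of a Born iteration. They later treated $C_tH^{1/2}(\mathbb T^3)$ as well \cite{LZ2}.

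In these critical results, continuity in time supplies the smallness that a short time interval supplies in subcritical problems. It is a real restriction, because uniform bounds on approximate solutions only place a weak limit in $L^\infty_t\Hc$. For the defocusing energy-critical NLS, Chen, Holmer and Shen \cite{CHS} recently removed the corresponding assumption, using the coercive energy and the global theory of strong solutions. Neither tool is available for the focusing equation \eqref{nls}.

Our main result is the following.

\begin{theorem}\label{main}
Let $\mu=\pm1$ and let $J\subset\R$ be an interval. Every distributional solution $u\in L^\infty_{\rm loc}(J;\Hc(\R^3))$ of \eqref{nls} is a strong solution. In particular, two such solutions that agree at one time agree on $J$.
\end{theorem}

This cannot be proved by a purely local argument. A strong solution that blew up with bounded $\Hc$-norm would have a weak limit at the blow-up time, and it would differ from the strong solution with that final value. We therefore have to prove the next statement as well.

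\begin{theorem}\label{norm}
Let $\mu=\pm1$, $u_0\in\Hc(\R^3)$, and let $u$ be the strong solution with $u(0)=u_0$ and maximal forward lifespan $[0,T_*)$. If $T_*<\infty$, then $\limsup_{t\uparrow T_*}\|u(t)\|_{\Hc}=\infty$.
\end{theorem}

For $\mu=1$, Theorem \ref{norm} is contained in the work of Kenig and Merle \cite{KM}. For $\mu=-1$, Merle and Rapha\"el \cite{MR} proved it for radial data in $\Hc\cap\dot H^1$, where they also obtained a logarithmic lower bound for the $L^3$-norm. We obtain only the upper limit, but assume neither symmetry nor regularity beyond $\Hc$.

In the focusing case, $\Hc=\dot B^{1/2}_{2,2}$ cannot be replaced in Theorem \ref{main} by $\dot B^{1/2}_{2,q}$ with $q>2$, nor by $L^3$. We do not address the analogous question for $\mu=1$.

\begin{theorem}\label{sharp}
Let $\mu=-1$ and $q>2$. There are $T>0$ and two distinct distributional solutions of \eqref{nls} in $C([0,T];L^3\cap\dot B^{1/2}_{2,q})$ with the same initial value.
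\end{theorem}

Let us describe the proofs. The estimates of \cite{LZ} and the Baire category theorem reduce Theorem \ref{main} to Theorem \ref{norm}. For the latter we follow the plan of \cite{MR}: rescale at a large frequency $N$, extract a limit with nonpositive energy, and exclude it by a Liouville theorem. Both steps need new arguments.

First, the data have infinite energy. The rescaled solution lives for a time $T\sim N^2$ without any uniform space-time bound, and during that time its high frequencies might feed energy into the concentrating part. We write $u=v+h$, where $v$ is driven by the low frequencies of $u$, and $h$ is the response to the high frequencies of the data. We show that $v$ is Gevrey regular of order two in time, uniformly in $T$. Consequently $v$ emits almost no radiation above the rescaled frequency $C\log T$. Only the frequencies of $u_0$ up to $CN\log N$ can then affect its energy. Since $\int^\infty\frac{d\Lambda}{\Lambda\log\Lambda}=\infty$, there are arbitrarily large $N$ for which the energy carried by these frequencies is negligible.

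Second, the limit is nonradial and may have infinite mass, so its velocity cannot be removed by a Galilean transformation. We use instead a virial identity in the two directions orthogonal to the momentum.

Several ideas come from earlier work. The splitting is inspired by Bourgain's high--low method \cite{Bou}, by determining modes and Gevrey regularity for the Navier--Stokes equations \cite{FP,FoT}, and by Dodson's long-time Strichartz estimates \cite{Dod}. A Lorentz space relative of our $L^\infty_tL^5_x$ estimate appears on the torus in \cite{LZ2}. The minimal counterexample method is that of \cite{KM}, and momentum conservation was used in virial arguments in \cite{DHR}. Directional virial identities were recently applied to the blow-up of $H^1$ solutions in \cite{Yang,FTB}. Theorem \ref{sharp} adapts the singular steady states that Ni and Sacks \cite{NS} used for the heat equation.

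\subsubsection*{Outline of the paper}
Section \ref{s2} contains the local theory and two auxiliary lemmas. In Section \ref{s3} we prove Duhamel estimates that are uniform in the length of the time interval. They are used in Section \ref{s4} to construct the decomposition $u=v+h$. The Liouville theorem is proved in Section \ref{s5}, Theorems \ref{main} and \ref{norm} in Section \ref{s6}, and Theorem \ref{sharp} in Section \ref{s7}.

\subsection{Notation}
We write $X\lesssim Y$ for $X\le CY$, and $S(t)=e^{it\Delta}$. We abbreviate $L^q_tL^r_x$ to $L^qL^r$ and $\|\cdot\|_{L^r_x}$ to $\|\cdot\|_r$, and put $\langle f,g\rangle=\operatorname{Re}\int f\bar g\,dx$ and $d_yf=f(\cdot+y)-f$. Fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. The operator $P_{\le N}$ has symbol $\chi(\xi/N)$, and $P_{>N}=1-P_{\le N}$, $P_N=P_{\le N}-P_{\le N/2}$. Finally, $\HH=\Hc\cap\dot H^1$ and
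\[
E(\phi)=\tfrac12\|\nabla\phi\|_2^2+\tfrac\mu4\|\phi\|_4^4,\qquad
\mathbf p(\phi)=\operatorname{Im}\int\bar\phi\,\nabla\phi,\qquad
\sigma_K(\phi)=\bigl\|\min\{|\xi|,K\}\hat\phi\bigr\|_{L^2_\xi}.
\]
The momentum $\mathbf p$ is understood as a pairing of $\Hc$ with $\dot H^{-1/2}$.

\section{Local theory and auxiliary estimates}\label{s2}
We use the dispersive estimate and the Strichartz estimates, including the endpoint pair $(2,6)$ \cite{KT}. We also use the local smoothing estimate \cite{CS}: for unit cubes $Q$ and $K\ge1$,
\begin{equation}\label{ls}
\|S(t)P_{>K}\phi\|_{L^2(\R\times Q)}\lesssim K^{-1/2}\|\phi\|_2.
\end{equation}

\subsubsection*{The Cauchy problem}
The following facts are classical; see \cite{CW,Kato,Caz} and \cite[Section 1]{MR}.

\begin{lemma}\label{local}
Strong solutions are determined by their initial values. Moreover:

\emph{(i)} For each $A\ge1$ there is $\vare_0(A)>0$ such that, if $\|\phi\|_{\Hc}\le A$, $0\in J$ and $\vare:=\|S(t)\phi\|_{L^5_{t,x}(J)}\le\vare_0(A)$, then the strong solution with datum $\phi$ exists on $J$ and $\|u-S(t)\phi\|_{L^\infty\Hc(J)}\le\vare$.

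\emph{(ii)} If $\phi\in\HH$, the strong solution exists for $|t|\le c\|\nabla\phi\|_2^{-4}$ and satisfies $\|\nabla u(t)\|_2\le2\|\nabla\phi\|_2$ there. Every distributional solution in $L^\infty_{\rm loc}\HH$ is strong, belongs to $C_t\HH$, and conserves $E$ and $\mathbf p$.
\end{lemma}

Strichartz and Bernstein give $\|S(t)\phi\|_{L^5_{t,x}(J)}\lesssim\|P_{>N}\phi\|_{\Hc}+|J|^{1/5}N^{2/5}\|\phi\|_{\Hc}$. Hence a strong solution that is bounded by $A$ in $\Hc$ and blows up at $T_*<\infty$ satisfies
\begin{equation}\label{conc}
\liminf_{t\uparrow T_*}\|P_{>N}u(t)\|_{\Hc}\ge c\,\vare_0(A)\qquad\text{for every }N.
\end{equation}

\subsubsection*{Weak limits}
Suppose that $u_n=v_n+h_n$ are solutions, with $v_n$ bounded in $L^\infty\HH$ and $h_n\to0$ in $L^\infty\Hc$. By the equation and the theorems of Arzel\`a--Ascoli and Rellich, a subsequence converges at every time, weakly in $\Hc$ and strongly in $L^3_{\rm loc}$. The limit is therefore a solution in $L^\infty\HH$.

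Summing $\|f\|^3_{L^4(Q)}\lesssim\|f\|^3_{L^3(Q)}+\|\nabla f\|^3_{L^2(Q)}$ over unit cubes gives
\begin{equation}\label{lions}
\|f\|_4^4\lesssim\|f\|_{\HH}^3\sup_Q\|f\|_{L^4(Q)}.
\end{equation}

\begin{lemma}\label{profile}
Let $\mu=-1$, and let $\phi_n$ be bounded in $\HH$ with $\limsup E(\phi_n)\le0$ and $\liminf\|\nabla\phi_n\|_2>0$. Then a subsequence of translates of $\phi_n$ converges weakly in $\HH$ to some $\phi\ne0$ with $E(\phi)\le0$.
\end{lemma}

\begin{proof}
Extract weak limits $\phi^1,\phi^2,\dots$ of translates successively, as in \cite{HK}. The remainders tend to zero in $L^4$ by \eqref{lions} and Rellich's theorem. By orthogonality and the Brezis--Lieb lemma, along a subsequence,
\[
\liminf\|\nabla\phi_n\|_2^2\ge\sum_j\|\nabla\phi^j\|_2^2,\qquad \lim\|\phi_n\|_4^4=\sum_j\|\phi^j\|_4^4 .
\]
The hypotheses imply that the last sum is positive and that $\sum_jE(\phi^j)\le0$. Hence some nonzero $\phi^j$ has nonpositive energy.
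\end{proof}

\subsubsection*{Solutions of small oscillation}
The argument of \cite{LZ} gives slightly more than is stated there. We repeat it in the form we need.

\begin{lemma}\label{osc}
There is $\vare_1>0$ such that a distributional solution $u\in L^\infty([\tau,\tau'];\Hc)$ with $\limsup_{t\downarrow\tau}\|u(t)-u(\tau)\|_{\Hc}<\vare_1$ is strong on some interval $[\tau,\tau+\delta]$.
\end{lemma}

\begin{proof}
On $[\tau,\tau+\delta]$, let $D_\tau G=\int_\tau^tS(t-s)G(s)\,ds$, $Y=L^\infty_t\dot B^{-1}_{\infty,\infty}$ and $Z=Y\cap L^5_{t,x}$. By \cite[Corollaries 2.4, 3.3 and Lemmas 3.1, 4.2]{LZ},
\begin{gather*}
\|D_\tau G\|_Y\lesssim\|G\|_{L^\infty L^1},\qquad
\|D_\tau G\|_Z\lesssim\min\{\|G\|_{L^5L^{15/13}},\|G\|_{L^{5/2}L^{15/11}}\},\\
\|D_\tau(aD_\tau G)\|_Z+\|D_\tau(a\overline{D_\tau G})\|_Z\lesssim\|a\|_{L^{5/2}\dot H^{3/10}}\|G\|_{L^\infty L^1}.
\end{gather*}
Let $U$ be the strong solution with $U(\tau)=u(\tau)$, and let $w=u-U$. Then $F(u)-F(U)=F(w)+aw+b\bar w$, with $a=2\mu(|U|^2+\operatorname{Re}U\bar w)$ and $b=\mu(U^2+Uw)$. By H\"older and the fractional Leibniz rule, the norms of $a$ and $b$ in $L^5L^{15/8}\cap L^{5/2}\dot H^{3/10}$ are at most
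\[
C\bigl(\|U\|_{L^5_{t,x}}+\||D|^{1/2}U\|_{L^{5/2}L^{30/7}}\bigr)\bigl(\|U\|_{L^\infty\Hc}+\|w\|_{L^\infty\Hc}\bigr),
\]
which tends to zero with $\delta$.

Put $\mathcal Kf=-iD_\tau(af+b\bar f)$ and $w_1=-iD_\tau F(w)$. Then $w=w_1+r$, where $r=\mathcal Kw\in Z$ and $r=\mathcal Kw_1+\mathcal Kr$. For small $\delta$ we have $\|\mathcal Kr\|_Z\le\frac12\|r\|_Z$ and $\|\mathcal Kw_1\|_Z\le\|w\|_{L^\infty L^3}^3$. Therefore, with absolute constants,
\[
\|w\|_Y\lesssim\|w\|^3_{L^\infty L^3}\lesssim\|w\|_{L^\infty\Hc}^2\|w\|_Y,
\]
where the last step is the refined Sobolev inequality of \cite{GMO}. Since $\|w\|_Y<\infty$, this gives $w=0$ if $\vare_1$ is small.
\end{proof}

\section{The high-frequency Duhamel estimates}\label{s3}
Fix a smooth function $\vartheta$ with $\vartheta=0$ on $(-\infty,0]$, $\vartheta=1$ on $[1,\infty)$ and $\|\vartheta^{(n)}\|_{L^\infty}\le C^{n+1}(n!)^{3/2}$. For functions on $\R\times\R^3$ and intervals $I\subset(0,\infty)$, define
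\[
D^IG(t)=\int_IS(s)G(t-s)\,ds,\qquad D=D^{(0,\infty)},\qquad
\cP G(t)=\int_0^1\vartheta'(s)S(s)P_{\le1}G(t-s)\,ds,
\]
and
\[
\cS(s)=\mathbf 1_{s\ge0}\bigl(1-\vartheta(s)P_{\le1}\bigr)S(s),\qquad
\cT G(t)=-i\int_0^\infty\cS(s)G(t-s)\,ds .
\]
Then
\begin{equation}\label{Tid}
\cT=-i(1-\cP)D=-iP_{>1}D+\cR,\qquad (i\pt_t+\Delta)\cT=1-\cP .
\end{equation}
Here $\cP$ and $\cR$ are convolutions with kernels that are supported in $0\le s\le1$ and are Schwartz in $x$, uniformly in $s$. All these operators commute with translations and are causal: the output at time $t$ depends only on the input up to time $t$. The operator $\cT$ is well defined on $L^\infty L^p$ for $1\le p<6/5$, since the dispersive bound is then integrable at infinity. By the Strichartz estimates,
\begin{equation}\label{Tstr}
\|\cT G\|_{L^\infty L^2\cap L^2L^6}\lesssim\|G\|_{L^2L^{6/5}},\qquad \|\cS(t)\phi\|_{L^2L^6}\lesssim\sigma_1(\phi).
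\end{equation}

For $a\in L^\infty L^3$, let $\|a\|_{\cM_5}$ and $\|a\|_{\cM_6}$ be the best constants, possibly infinite, in
\[
\|\cT(af)\|_{L^\infty L^5}\le\|a\|_{\cM_5}\|f\|_{L^\infty L^{15/8}},\qquad
\|\cT(af)\|_{L^2L^6}\le\|a\|_{\cM_6}\|f\|_{L^2L^2}.
\]
These norms are translation invariant, depend only on $|a|$, and increase with $|a|$. We begin with a general bound for them.

\begin{lemma}\label{disp}
For $\lambda>0$ we have
\begin{align}
\|D^{(0,\lambda)}G\|_{L^\infty L^5}&\lesssim\lambda^{\frac1{10}}\|G\|_{L^\infty L^{5/4}},&
\|D^{(\lambda,\infty)}G\|_{L^\infty L^5}&\lesssim\lambda^{-\frac1{10}}\|G\|_{L^\infty L^{15/14}},\label{d5}\\
\|D^{(0,\lambda)}G\|_{L^2L^6}&\lesssim\lambda^{\frac12}\|G\|_{L^2L^2},&
\|D^{(\lambda,\infty)}G\|_{L^2L^6}&\lesssim\lambda^{-\frac16}\|G\|_{L^2L^{18/17}}.\label{d6}
\end{align}
Moreover, $\|a\|_{\cM_6}\lesssim\|a\|_{L^\infty L^3}$ and
\begin{equation}\label{Mint}
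\|a\|_{\cM_5}+\|a\|_{\cM_6}+\|a\|_{L^\infty L^3}\lesssim\|a\|_{L^\infty L^5}^{5/9}\|a\|_{L^\infty L^2}^{4/9}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{d5} follows from $\|S(s)\|_{L^{5/4}\to L^5}\lesssim s^{-9/10}$. The first bound in \eqref{d6} follows from the Minkowski and Strichartz inequalities on time intervals of length $\lambda$.

For the other two, fix $t$ and let $I=(t-2\lambda,t-\lambda)$. The map $G\mapsto D^{(\lambda,2\lambda)}G(t)$ has norm $O(1)$ from $L^2(I;L^{6/5})$ to $L^2$, and norm $O(\lambda^{-1})$ from $L^2(I;L^1)$ to $L^\infty$. By interpolation,
\[
\|D^{(\lambda,2\lambda)}G(t)\|_r\lesssim\lambda^{\frac2r-1}\|G\|_{L^2(I;L^p)},\qquad \frac1p=1-\frac1{3r}.
\]
Taking the $L^\infty_t$- or $L^2_t$-norm costs a factor $\lambda^{1/2}$. We choose $r=5$ and $r=6$ respectively, and sum over dyadic intervals.

The bound for $\cM_6$ follows from \eqref{Tstr}. By \eqref{Tid}, \eqref{d5} and optimization in $\lambda$,
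\[
\|a\|_{\cM_5}\lesssim\|a\|_{L^\infty L^{15/4}}^{1/2}\|a\|_{L^\infty L^{5/2}}^{1/2}+\|a\|_{L^\infty L^3}.
\]
Interpolating each norm between $L^2$ and $L^5$ gives \eqref{Mint}.
\end{proof}

The low frequencies of a solution need not be small in $L^3$. They are nevertheless small in the norms just defined.

\begin{lemma}\label{low}
Let $u$ be a strong solution on a compact interval with $\|u\|_{L^\infty\Hc}\le A$, extended by zero to all times. For dyadic $\nu\le1$,
\[
\|P_{\le\nu}u\|_{\cM_5}+\|P_{\le\nu}u\|_{\cM_6}\le C(A)\nu^{1/300}.
\]
\end{lemma}

\begin{proof}
It suffices to prove the bound $C(A)M^{1/300}$ for each $P_Mu$ with dyadic $M\le1$. The contribution of $\cR$ is $O(\|P_Mu\|_{L^\infty_{t,x}})=O(M)$. After rescaling, it remains to show that
\begin{equation}\label{lowgoal}
\|P_{>K}D(bf)\|_{L^qL^r}\lesssim K^{-1/300}\|f\|_{L^qL^c},\qquad (q,r,c)\in\{(\infty,5,\tfrac{15}8),(2,6,2)\},
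\end{equation}
where $K=1/M$, and $b=P_1\tilde u$ for a rescaled solution $\tilde u$.

Since $F(\tilde u)\in L^\infty L^1$, the equation shows that $b$ and $\pt_tb$ are bounded in $L^\infty H^2$ on the time interval of $\tilde u$. Hence $b$ is bounded in $L^\infty(L^2\cap L^\infty)$. Moreover, $\sum_Q\|b\|^2_{L^\infty(I\times Q)}\lesssim1$ for each unit time interval $I$, where $Q$ runs over a tiling by unit cubes. By \eqref{ls}, if $|I|\le L$ and $L\ge1$, then
\begin{equation}\label{bls}
\|b\,S(t)P_{>K}\phi\|_{L^2(I\times\R^3)}\lesssim(L/K)^{1/2}\|\phi\|_2 .
\end{equation}

Split $D=D^{(0,1/L)}+D^{(1/L,L)}+D^{(L,\infty)}$. By \eqref{d5}, \eqref{d6} and H\"older, the first and last terms contribute $O(L^{-1/10})$ to the constant in \eqref{lowgoal}. For the middle term, fix $t$ and let $I=(t-L,t-1/L)$. The map $f\mapsto P_{>K}D^{(1/L,L)}(bf)(t)$ has norm $O((L/K)^{1/2})$ from $L^2(I;L^2)$ to $L^2$, by the dual of \eqref{bls}. By the dispersive estimate, it has norm $O(L^2)$ from $L^2(I;L^2)$ to $L^\infty$, and also from $L^2(I;L^{9/5})$ to $L^\infty$. By interpolation, its norm from $L^2(I;L^c)$ to $L^r$ is $O(K^{-1/6}L^2)$ in both cases of \eqref{lowgoal}. Taking the $L^q_t$-norm costs $L^{1/2}$. The choice $L=K^{1/30}$ proves \eqref{lowgoal}.
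\end{proof}

\section{Estimation of the energy}\label{s4}
The next proposition replaces energy conservation. Its constants do not depend on $T$.

\begin{proposition}\label{dec}
For each $A\ge1$ there are $\nu_0,C_1>0$ with the following property. Let $\nu\le\nu_0$ be dyadic, let $T\ge2$, and let $u$ be a strong solution on $[0,T]$ with $u(0)=u_0$ and
\begin{equation}\label{hyp}
\|u\|_{L^\infty\Hc}\le A,\qquad\|P_{>\nu}u\|_{L^\infty\Hc}\le\nu .
\end{equation}
Then $u=v+h$ on $[1,T]$, where $v(t)\in\HH$, $\|v(t)\|_4\lesssim1$, and
\begin{gather}
\|h(t)\|_2\lesssim\sigma_1(u_0),\qquad \sigma_K(h(t))\lesssim\sigma_K(u_0)\quad\text{for }K\ge1,\label{hest}\\
E(v(t))\lesssim\sigma_1(u(1))+\sigma_K(u_0)\bigl(1+\|\nabla v(t)\|_2\bigr)\quad\text{for }K\ge C_1\log(1+T).\label{Eest}
\end{gather}
The implicit constants depend only on $A$.
\end{proposition}

\begin{proof}
\emph{Step 1: Setting.} Extend $u$ by zero. Duhamel's formula reads
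\[
u=\mathbf 1_{t\ge0}S(t)u_0-\mathbf 1_{t>T}S(t-T)u(T)-iDF(u).
\]
Applying $1-\cP$, we find
\[
u=g+w_*+e,\qquad g=\cP u,\quad w_*=\cT F(u),\quad e=\cS(t)u_0-\cS(t-T)u(T).
\]
Applying $P_{>1}$ instead shows that $P_{>1}DF(u)$ is bounded in $L^\infty L^2$. So is $\cR F(u)$, because $F(u)\in L^\infty L^1$. Together with \eqref{Tstr}, this gives $\rho=\rho(A)$ such that
\[
\|w_*\|_{L^\infty L^2}\le\rho,\qquad\|e\|_{L^2L^6}\le\rho .
\]

Take $\psi\in C_c^\infty((-1,1))$ with $\psi=1$ near $0$ and $\sum_{j\in\mathbb Z}\psi(\cdot-j)=1$. For $j\ge0$, let $\Pi_j$ be the Fourier multiplier in time with symbol $\psi(|\tau|^{1/2}-j)$. Then $\sum_{j\ge0}\Pi_j=1$, and the kernels of the $\Pi_j$ are uniformly bounded in $L^1(\R)$. The kernel $k$ of $\cP$ satisfies $\|\pt_t^nk\|_{L^1(\R^4)}\le C^{n+1}(n!)^{3/2}$. For $j\ge2$, Bernstein's inequality gives $\|\Pi_jk\|_{L^1}\le C(Cj^{-2})^n\|\pt_t^nk\|_{L^1}$. Choosing $n=j$, we obtain
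\begin{equation}\label{kj}
\|\Pi_jk\|_{L^1(\R^4)}\lesssim2^{-j}\qquad(j\ge0).
\end{equation}

We shall choose $B=B(A)$ large, then $\delta$ small with $\delta^5B^4\le1$, and finally $\nu_0$. We have $\|P_{>\nu}u\|_{L^\infty L^2}\le\nu^{1/2}$ by \eqref{hyp}. Hence Bernstein's inequality and Lemmas \ref{disp} and \ref{low} give, for $\nu_0$ small enough,
\begin{equation}\label{small}
\|P_{\le2}u\|_{L^\infty L^5}+\|P_{\le2}u\|_{\cM_5}+\|P_{\le2}u\|_{\cM_6}+\|u\|_{\cM_6}\le\delta .
\end{equation}

\emph{Step 2: Construction of $v$.} Let $\cW$ be the set of functions $w$ that vanish for $t<0$ and satisfy
\[
\|w\|_{L^\infty L^2}\le B,\qquad\|\Pi_jw\|_{L^\infty L^5}\le\delta2^{-j}\quad(j\ge0).
\]
The set $\cW_T=\{w\in\cW:\|w-w_*\|_{L^2L^6}\le\rho\}$ is complete for the $L^2L^6$-distance. We look for a fixed point of $\Phi(w)=\cT F(g+w)$ in $\cW_T$.

For $w\in\cW$, put $v=g+w$ and $v_j=\Pi_jv$. We use $\Pi_jg=(\Pi_jk)*P_{\le2}u$ with \eqref{kj} and \eqref{small}, and we apply \eqref{Mint} to $\Pi_jw$. This gives
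\begin{equation}\label{vj}
\|v_j\|_{L^\infty L^5}\lesssim\delta2^{-j},\qquad
\|v_j\|_{\cM_5}+\|v_j\|_{\cM_6}\lesssim\delta^{5/9}2^{-5j/9},\qquad
\|v_j\|_{L^\infty L^3}\le CA2^{-5j/9},
\end{equation}
where the last constant $C$ is absolute.

Expand $F(v)$ into products of three of the $v_j$ or their conjugates, and order the indices as $j_1\ge j_2\ge j_3$. By the support of the time Fourier transform, such a product is annihilated by $\Pi_n$, $n\ge1$, unless $\sum_m(j_m+1)^2\ge(n-1)^2$. For $x\ge y\ge z\ge0$ we have $x^2+y^2+z^2\le(x+\frac{y+z}2)^2$. Thus only the terms with
\begin{equation}\label{index}
j_1+\tfrac12(j_2+j_3)\ge n-3
\end{equation}
contribute. We estimate the three factors in $L^\infty L^5$, $\cM_5$ and $L^\infty L^3$ respectively. Since $\frac59>\frac12$,
\[
\|\Pi_n\Phi(w)\|_{L^\infty L^5}\lesssim\delta^{14/9}\sum_{\eqref{index}}2^{-j_1-\frac59(j_2+j_3)}
\lesssim\delta^{14/9}2^{-n}\sum_{j_2,j_3}2^{-\frac{j_2+j_3}{18}}\lesssim\delta^{14/9}2^{-n}.
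\]
This is at most $\delta2^{-n}$ for small $\delta$.

Next, let $a$ and $a'$ each be either $u$ or of the form $g+w$ with $w\in\cW$. They are $O(\delta^{5/9})$ in $\cM_6$ and at most $CA$ in $L^\infty L^3$. Since $|F(a)-F(a')|\lesssim(|a|+|a'|)^2|a-a'|$, we have, for small $\delta$,
\begin{equation}\label{lip}
\begin{aligned}
\|\cT(F(a)-F(a'))\|_{L^2L^6}&\le\tfrac14\|a-a'\|_{L^2L^6},\\
\|\cT(F(a)-F(a'))\|_{L^\infty L^2}&\le CA^2\|a-a'\|_{L^2L^6}.
\end{aligned}
\end{equation}
If $w\in\cW_T$, then $\|g+w-u\|_{L^2L^6}\le2\rho$. Therefore $\|\Phi(w)-w_*\|_{L^2L^6}\le\rho/2$ and $\|\Phi(w)\|_{L^\infty L^2}\le\rho+2CA^2\rho=:B$. Also $\Phi(w)=0$ for $t<0$, by causality. So $\Phi$ is a contraction of $\cW_T$.

It remains to see that $\cW_T$ is nonempty. Everything above applies to the restriction of $u$ to $[0,T']$, for any $T'\in[0,T]$, with the same set $\cW$. The corresponding function $w_*$ is uniformly continuous in $T'$ for the $L^2L^6$-distance, since $F(u)\in L^2L^{6/5}$. The fixed point for $T'$ lies within $\rho/2$ of $w_*$. Hence it belongs to $\cW_{T''}$ whenever $T''-T'$ is below a fixed positive number. Starting from $0\in\cW_0$, we reach $T$ in finitely many steps.

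From now on, $w\in\cW_T$ is the fixed point, $v=g+w$ and $h=u-v$.

\emph{Step 3: Regularity of $v$.} The function $g$ is smooth, and each of its derivatives is bounded in $L^\infty L^3$. By \eqref{vj}, $v$ and $\pt_tv$ are bounded in $L^\infty(L^3\cap L^5)$. The equation
\begin{equation}\label{weq}
\Delta w=-i\pt_tw+(1-\cP)F(v)
\end{equation}
therefore bounds $w(t)$ in $W^{2,3}+W^{2,5/3}\subset L^\infty$. Using it once more, we get
\begin{equation}\label{W23}
\|v\|_{L^\infty W^{2,3}}+\|v\|_{L^\infty_{t,x}}\lesssim1 .
\end{equation}

By \eqref{vj} and \eqref{index}, $\|\Pi_jF(v)\|_{L^\infty L^{5/3}}\lesssim2^{-j}$. Interpolation with \eqref{W23} gives $\|\Pi_jF(v)\|_{L^\infty L^2}\lesssim2^{-5j/6}$. Consequently, for some $C_2=C_2(A)\ge1$ and with $0^0=1$,
\begin{equation}\label{gevrey}
\|\pt_t^nF(v)\|_{L^\infty L^2}\lesssim\sum_{j\ge0}(j+1)^{2n}2^{-5j/6}\lesssim(C_2n)^{2n}\qquad(n\ge0).
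\end{equation}
Since $F(v)=0$ for $t\le0$, it follows that $w\in C^\infty(\R;L^2)$. By \eqref{weq} and induction, $w\in C^\infty(\R;H^m)$ for every $m$. In particular $v(t)\in\HH$.

For $K\ge2$ we have $P_{>K}v=-iP_{>K}DF(v)$. On the Fourier side, we integrate by parts $n$ times in $\int_0^te^{-i(t-s)|\xi|^2}\widehat{F(v)}(s,\xi)\,ds$. The boundary terms at $s=0$ vanish, and \eqref{gevrey} yields
\[
\|\Delta P_{>K}v(t)\|_2\lesssim\sum_{m<n}\Bigl(\frac{C_2m}K\Bigr)^{2m}+tK^2\Bigl(\frac{C_2n}K\Bigr)^{2n}.
\]
Choose $n=\lfloor K/(2C_2)\rfloor$. For a sufficiently large $C_1=C_1(A)$ we conclude that
\begin{equation}\label{rad}
\|\Delta P_{>K}v(t)\|_2\lesssim1\qquad\text{if }t\ge1\text{ and }K\ge C_1\log(1+t).
\end{equation}

\emph{Step 4: Estimates for $h$.} From now on, time norms are taken over $t<T$, which causality permits. In this range,
\[
h=\cS(t)u_0+\cT(F(u)-F(v)),
\]
and $h\in L^2L^6$ by construction. For $t\ge1$ we have $\cS(t)u_0=P_{>1}S(t)u_0$. Thus \eqref{Tstr} and \eqref{lip} give
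\begin{equation}\label{h26}
\|h\|_{L^2L^6}+\sup_{1\le t\le T}\|h(t)\|_2\lesssim\sigma_1(u_0).
\end{equation}

Let $a$ be the sum of $|u|+|v|$ and its translate by $y$. Then
\[
|d_y(F(u)-F(v))|\lesssim a^2|d_yh|+a\,|h|\,|d_yv|,
\]
and $\|d_yv\|_{L^\infty L^3}\lesssim|y|$ by \eqref{W23}. For small $\delta$, the first term is absorbed in $L^2L^6$ as in \eqref{lip}. The second is estimated by \eqref{Tstr} and \eqref{h26}. We obtain
\[
\|d_yh\|_{L^2L^6}+\sup_{1\le t\le T}\|d_yh(t)\|_2\lesssim\|d_yu_0\|_2+|y|\,\sigma_1(u_0).
\]
By Plancherel, the mean of $\|d_y\phi\|_2^2$ over $|y|\le1/K$ is comparable to $K^{-2}\sigma_K(\phi)^2$. This proves \eqref{hest}.

\emph{Step 5: A modified energy.} On $[1,T]$, put
\[
\Gamma=-\Delta v+F(v),\qquad\ell=\cP(F(u)-F(v)),\qquad\cL f=-\Delta f+\mu(2|v|^2f+v^2\bar f).
\]
The operator $\cL$ is symmetric for $\langle\cdot,\cdot\rangle$. By \eqref{Tid} and \eqref{nls},
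\[
i\pt_tv=\Gamma+\ell,\qquad\pt_t\Gamma=\cL\pt_tv,\qquad i\pt_tu=\Gamma+\cL h+\mathcal Q,\qquad|\mathcal Q|\lesssim(|u|+|v|)|h|^2 .
\]
Define $\widetilde E=E(v)+\langle\Gamma,h\rangle$. This may be differentiated, because $\Gamma$ is smooth in time with values in every $H^m$, while $h\in C_tL^2$ and $\pt_th\in C_tH^{-2}$. The terms linear in $h$ cancel:
\begin{align*}
\frac{d\widetilde E}{dt}=\langle\Gamma,\pt_tu\rangle+\langle\pt_tv,\cL h\rangle
&=\langle i\Gamma,\cL h+\mathcal Q\rangle-\langle i\Gamma+i\ell,\cL h\rangle\\
&=\langle i\Gamma,\mathcal Q\rangle-\langle\cL(i\ell),h\rangle .
\end{align*}
We have $\|\Gamma\|_{L^\infty L^3}\lesssim1$ by \eqref{W23}, and $\|\mathcal Q\|_{L^1L^{3/2}}\lesssim\|h\|_{L^2L^6}^2$. Since $\cP$ is smoothing in $x$, we also have $\|\cL(i\ell)\|_{L^2L^{6/5}}\lesssim\|h\|_{L^2L^6}$. Hence, by \eqref{h26},
\begin{equation}\label{incr}
|\widetilde E(t)-\widetilde E(1)|\lesssim\sigma_1(u_0)^2\lesssim\sigma_1(u_0).
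\end{equation}

For $K\ge C_1\log(1+T)$, the bounds \eqref{rad} and \eqref{hest} give
\begin{equation}\label{corr}
\begin{aligned}
|\langle\Gamma,h\rangle|&\le\|\nabla v\|_2\|\nabla P_{\le K}h\|_2+\bigl(\|\Delta P_{>K}v\|_2+\|F(v)\|_2\bigr)\|h\|_2\\
&\lesssim\sigma_K(u_0)\bigl(1+\|\nabla v\|_2\bigr).
\end{aligned}
\end{equation}
Finally, use \eqref{rad} at $t=1$ with $K=K_0:=C_1\log2$, together with $\|\nabla f\|_2^2\le\|f\|_2\|\Delta f\|_2$ for $f=P_{>K_0}v(1)$. Since $\|v\|_4^4\lesssim\|v\|_3^2\|\nabla v\|_2^2$, this yields
\[
|E(v(1))|\lesssim\|\nabla v(1)\|_2^2\lesssim\sigma_1(v(1))^2+\sigma_1(v(1))\lesssim\sigma_1(u(1))+\sigma_1(u_0)\lesssim1 .
\]
Combining this with \eqref{incr} and \eqref{corr} proves \eqref{Eest}.
\end{proof}

\section{A Liouville theorem}\label{s5}
We now exclude the limits that will arise from Proposition \ref{dec}. For radial solutions, a stronger statement is \cite[Theorem 1]{MR}.

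\begin{proposition}\label{liou}
Let $\mu=-1$. If $V\in C([0,\infty);\HH)$ solves \eqref{nls}, $E(V)\le0$ and $\|V\|_*:=\sup_t\|V(t)\|_{\Hc}<\infty$, then $V=0$.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the set of nonzero solutions satisfying these hypotheses. Suppose that it is nonempty, and put $A_c=\inf_{\mathcal G}\|V\|_*$. We write $\kappa(t)=\|\nabla V(t)\|_2^2$; this quantity scales like a frequency.

Interpolating multiplication operators between $L^2$ and $\dot H^1$ gives
\begin{equation}\label{mom}
\Bigl|\int\bar f\,X\cdot\nabla f'\Bigr|\lesssim(\|X\|_\infty+\|\nabla X\|_3)\|f\|_{\Hc}\|f'\|_{\Hc}
\end{equation}
for vector fields $X$. In particular, solutions bounded in $\Hc$ satisfy
\begin{equation}\label{mass}
\Bigl|\frac d{dt}\int\chi\Bigl(\frac{x-y}R\Bigr)|V|^2\,dx\Bigr|\lesssim\frac1R .
\end{equation}

\emph{Step 1: Compactness.} Let $V_n\in C([0,T_n];\HH)$ be solutions with
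\[
T_n\to\infty,\qquad E(V_n)\le0,\qquad\|\nabla V_n(0)\|_2=1,\qquad\limsup\|V_n\|_{L^\infty\Hc}\le A_c .
\]
Assume that $\|\nabla V_n(t)\|_2$ is bounded uniformly in $n$ on each bounded interval. We claim that, after translations and along a subsequence, $V_n(0)\to V(0)$ in $\Hc$ for some $V\in\mathcal G$ with $\|V\|_*=A_c$.

By Lemma \ref{profile}, we may assume that $V_n(t)\rightharpoonup V(t)$ for all $t$, with $V\in\mathcal G$ and $\|V\|_*\le A_c$. By minimality, $\|V\|_*=A_c$. Given a small $\vare>0$, choose $t_1$ with $\|V(t_1)\|_{\Hc}^2\ge A_c^2-\vare^2$. Then $r_n=V_n-V$ satisfies $\limsup\|r_n(t_1)\|_{\Hc}\le\vare$, and
\[
(i\pt_t+\Delta)r_n=F(r_n)+e_n,\qquad|e_n|\lesssim|V|^2|r_n|+|V||r_n|^2 .
\]
For each $t$, the sequence $r_n(t)$ is bounded in $L^6$ and tends to zero in $L^4_{\rm loc}$. Approximating $V(t)$ in $L^6$ by test functions, we get $\|e_n(t)\|_2\to0$. Hence $e_n\to0$ in $L^1([0,t_1];L^2)$. Also $\nabla e_n$ is bounded in $L^2([0,t_1];L^{6/5})$. By Strichartz and interpolation, the Duhamel integral of $e_n$ tends to zero in the norm $\|f\|_{\dot S}=\||D|^{1/2}f\|_{L^\infty L^2\cap L^2L^6}$. On every interval $[t,t_1]\subset[0,t_1]$ we thus have
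\[
\|r_n\|_{\dot S}\lesssim\vare+\|r_n\|_{\dot S}^3+o(1).
\]
A continuity argument gives $\limsup\|r_n(0)\|_{\Hc}\lesssim\vare$, which proves the claim.

\emph{Step 2: A minimal solution.} Take $W_n\in\mathcal G$ with $\|W_n\|_*\to A_c$. If $\|\nabla W_n(t)\|_2$ is bounded in $t$, choose $t_n$ at which it exceeds half of its supremum, and consider $W_n(t_n+t)$. Otherwise, choose $t_n\ge n$ at which it is at least $1$ and is maximal over $[0,t_n]$, and consider $\overline{W_n(t_n-t)}$. After rescaling, Step 1 applies. It yields $V\in\mathcal G$ with $\|V\|_*=A_c$. We fix this $V$, and let constants depend on it.

Since $\|V(t)\|_4^4\ge2\kappa(t)$, the inequality \eqref{lions} and interpolation with $L^6$ provide $c_1>0$ and points $x(t)$ such that
\[
V^{t_0}(t,x):=\frac1{\kappa(t_0)}V\Bigl(t_0+\frac t{\kappa(t_0)^2},\,x(t_0)+\frac x{\kappa(t_0)}\Bigr)
\]
satisfies
\begin{equation}\label{bub}
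\|\nabla V^{t_0}(0)\|_2=1,\qquad\int_{|x|\le1}|V^{t_0}(0)|^2\ge c_1\qquad(t_0\ge0).
\end{equation}

\emph{Step 3: Control of scale and position.} We claim that, for each $L$,
\begin{equation}\label{slow}
\sup\bigl\{\|\nabla V^{t_0}(t)\|_2:\ t_0\ge0,\ |t|\le L,\ t\ge-t_0\kappa(t_0)^2\bigr\}<\infty .
\end{equation}
Otherwise there are $t_n$ and $|s_n|\le L$ with $B_n=\|\nabla V^{t_n}(s_n)\|_2^2\to\infty$. We may assume that $B_n$ is the maximum over the segment between $0$ and $s_n$. By Lemma \ref{local}(ii), $|s_n|\gtrsim1$. Rescale by $B_n$ at time $s_n$ and run time towards $0$, conjugating if necessary. The resulting intervals have length $B_n^2|s_n|\to\infty$, so Step 1 applies. Thus, along a subsequence, $V^{t_n}(s_n)$ is within $o(1)$ in $L^3$ of a function supported in a set of measure $o(1)$. Its mass in $|x|\le2R$ therefore tends to zero for each fixed $R$. By \eqref{mass} and \eqref{bub}, this mass is at least $c_1-CL/R$ for $R\ge1$. This is a contradiction for large $R$, and \eqref{slow} follows.

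By \eqref{slow} and Step 1, every sequence $V^{t_n}(0)$ has a subsequence of translates that converges in $\Hc$. The translations are bounded, by \eqref{bub}. Hence
\begin{equation}\label{cpt}
\{V^{t_0}(0):t_0\ge0\}\quad\text{is precompact in }\Hc .
\end{equation}
Interpolating with the $L^6$ bound, we find for each $\vare>0$ a constant $C_\vare$ with
\begin{equation}\label{tail}
\int_{|x-x(t)|\ge C_\vare/\kappa(t)}|V(t)|^4\le\vare\kappa(t).
\end{equation}

Let $|t'-t|\le c\kappa(t)^{-2}$ with $c$ small. Lemma \ref{local}(ii) gives $\kappa(t')\sim\kappa(t)$. By \eqref{mass} and \eqref{bub}, the function $V(t')$ has mass $\gtrsim1/\kappa(t)$ within distance $2/\kappa(t)$ of $x(t)$. Then \eqref{cpt} implies $|x(t')-x(t)|\lesssim1/\kappa(t)$. A time interval of length $c\kappa^{-2}$ contributes an amount comparable to $1/\kappa$ to $s(t):=\int_0^t\kappa$. Cutting $[0,t]$ into such intervals, we obtain
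\begin{equation}\label{pos}
|x(t)|+\kappa(t)^{-1}\lesssim1+s(t).
\end{equation}

Next, $T\kappa(T)^2\to\infty$ as $T\to\infty$. Indeed, if it were bounded along a sequence, then $\kappa(0)/\kappa(T)\to\infty$ along that sequence, contrary to \eqref{slow}. Lemma \ref{local}(ii) also gives $\kappa(t)^{-2}\lesssim\kappa(T)^{-2}+T$ for $t\le T$. Hence, as $T\to\infty$,
\begin{equation}\label{sT}
s(T)\gtrsim T^{1/2},\qquad s(T)\kappa(T)\to\infty .
\end{equation}

\emph{Step 4: The transverse virial identity.} Rotate the coordinates so that the conserved momentum $\mathbf p(V)$ is parallel to the $x_3$-axis. The Sobolev inequality $\|V\|_6\lesssim\prod_j\|\pt_jV\|_2^{1/3}$ gives
\[
2\kappa\le\|V\|_4^4\le\|V\|_3^2\|V\|_6^2\lesssim\kappa^{2/3}\|\pt_3V\|_2^{2/3}.
\]
Thus $\|V\|_4^4\lesssim\kappa$, and there is $c_0>0$ such that
\begin{equation}\label{coer}
2\|\pt_1V\|_2^2+2\|\pt_2V\|_2^2-\|V\|_4^4=4E(V)-2\|\pt_3V\|_2^2\le-c_0\kappa .
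\end{equation}

Choose $\zeta\in C_c^\infty(\R^3)$ with $0\le\zeta\le1$, $\zeta=1$ on the unit ball and $|x||\nabla\zeta|\le\vare$. Set
\[
X(x)=\zeta(x/R)\,(x_1,x_2,0),\qquad\mathcal V(t)=\operatorname{Im}\int\bar V\,X\cdot\nabla V .
\]
The local conservation of momentum, \eqref{coer} and the bound for $V$ in $L^3$ give
\begin{align*}
\mathcal V'&=2\int\pt_kX_j\operatorname{Re}(\pt_j\bar V\pt_kV)-\frac12\int(\operatorname{div}X)|V|^4-\frac12\int(\Delta\operatorname{div}X)|V|^2\\
&\le-c_0\kappa+C\vare\kappa+\int_{|x|\ge R}|V|^4+\frac{C_\vare}R .
\end{align*}
Fix $\vare$ small, and take $R=\Theta s(T)$ with a large constant $\Theta$. By \eqref{pos} and \eqref{tail}, for large $T$ and all $t\le T$ we have $|x(t)|\le R$ and $\int_{|x|\ge R}|V|^4\le\vare\kappa$. Since $T/R\lesssim s(T)/\Theta$ by \eqref{sT}, we obtain
\begin{equation}\label{vir}
\mathcal V(T)-\mathcal V(0)\le-\tfrac14c_0s(T).
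\end{equation}

On the other hand, $X(x(t))$ is orthogonal to $\mathbf p(V)$. So we may replace $X$ by $X-X(x(t))$ in $\mathcal V(t)$. By \eqref{cpt}, each $V^t(0)$ lies within $\vare'$ in $\Hc$ of one of finitely many test functions. For these we use $\|\nabla X\|_\infty\lesssim1$, and for the error we use \eqref{mom}. This gives
\[
|\mathcal V(t)|\le C\vare'R+C_{\vare'}\kappa(t)^{-1}\qquad(0\le t\le T),
\]
with $C$ independent of $\vare'$. By \eqref{sT}, both $\mathcal V(0)$ and $\mathcal V(T)$ are $o(s(T))$. This contradicts \eqref{vir}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{norm}}\label{s6}

\begin{proof}[Proof of Theorem \ref{norm}]
Suppose that $\|u(t)\|_{\Hc}\le A$ on $[0,T_*)$, with $A\ge1$. By scaling we may take $T_*=1$. Fix a dyadic $\nu\le\nu_0(A)$ smaller than the right-hand side of \eqref{conc}. By Fubini,
\begin{equation}\label{fub}
\int_0^\infty\sigma_\Lambda(u_0)^2\,\frac{d\Lambda}{\Lambda^2}=2\|u_0\|_{\Hc}^2<\infty .
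\end{equation}
Since $\int^\infty\frac{d\Lambda}{\Lambda\log\Lambda}=\infty$, there are $\Lambda_n\to\infty$ with $\sigma_{\Lambda_n}(u_0)^2\Lambda_n^{-1}\log\Lambda_n\to0$. Put
\[
K_n=2C_1\log\Lambda_n,\qquad N_n=\Lambda_n/K_n,\qquad u_n(t,x)=N_n^{-1}u(N_n^{-2}t,N_n^{-1}x).
\]
By scaling,
\begin{equation}\label{good}
\sigma_{K_n}(u_n(0))^2=N_n^{-1}\sigma_{\Lambda_n}(u_0)^2\longrightarrow0 .
\end{equation}

The set $u([0,\frac12])$ is compact in $\Hc$. Hence $\sigma_1(u_n(t))$ and $\|P_{>\nu}u_n(t)\|_{\Hc}$ tend to zero uniformly for $t\le N_n^2/2$. By \eqref{conc}, for large $n$ there is a first time $T_n\in(N_n^2/2,N_n^2)$ with $\|P_{>\nu}u_n(T_n)\|_{\Hc}=\nu$. Moreover, $K_n\ge C_1\log(1+T_n)$ for large $n$.

Proposition \ref{dec} gives $u_n=v_n+h_n$ on $[1,T_n]$. By \eqref{hest} and \eqref{fub}, uniformly on this interval,
\[
\|h_n\|_{\Hc}^2\lesssim\|h_n\|_2^2+\int_1^\infty\sigma_K(h_n)^2\frac{dK}{K^2}
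\lesssim\sigma_1(u_n(0))^2+\int_{N_n}^\infty\sigma_\Lambda(u_0)^2\frac{d\Lambda}{\Lambda^2}\longrightarrow0 .
\]
By \eqref{Eest} and \eqref{good}, $E(v_n(t))\le o(1)(1+\|\nabla v_n(t)\|_2)$, again uniformly. Since $\|v_n(t)\|_4\lesssim1$, it follows that $v_n$ is bounded in $L^\infty([1,T_n];\HH)$ and that $\limsup E(v_n(T_n))\le0$. In addition, $\|P_{>\nu}v_n(T_n)\|_{\Hc}\to\nu$, so $\liminf\|\nabla v_n(T_n)\|_2>0$.

For $\mu=1$ this is already a contradiction. For $\mu=-1$, Lemma \ref{profile} gives points $x_n$ such that, along a subsequence, $v_n(T_n,x_n+\cdot)\rightharpoonup\phi\ne0$ with $E(\phi)\le0$. A further subsequence of $\overline{u_n(T_n-t,x_n+x)}$ converges to a solution $V\in L^\infty([0,\infty);\HH)$ with $V(0)=\bar\phi$. By Lemma \ref{local}(ii), this contradicts Proposition \ref{liou}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $J$ is compact and $\|u(t)\|_{\Hc}\le A$ on $J$. Let $\Omega$ be the set of times that have a relative neighborhood on which $u$ is strong, and let $\Sigma=J\setminus\Omega$. By Theorem \ref{norm}, applied in both time directions, the restriction of $u$ to a component of $\Omega$ extends as a strong solution to the closure of that component. By weak continuity, the extension coincides with $u$.

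Suppose that the closed set $\Sigma$ is nonempty, and let $\vare>0$ be small in terms of $A$. Cover $\Hc$ by countably many closed balls of radius $\vare/2$. Their preimages under $u$ are closed, by weak continuity. Baire's theorem on $\Sigma$ gives $t_0\in\Sigma$ and a relatively open interval $I\ni t_0$ such that
\[
\|u(t)-u(t_0)\|_{\Hc}\le\vare\qquad(t\in\Sigma\cap I).
\]
Shrinking $I$, we may assume that
\[
\|S(t)u(t_0)\|_{L^5_{t,x}([-|I|,|I|])}+\sup_{|t|\le|I|}\|S(t)u(t_0)-u(t_0)\|_{\Hc}\le\vare .
\]

Let $t\in I\setminus\Sigma$. Among the points of $\Sigma$ in the closed segment from $t_0$ to $t$, let $t'$ be the nearest to $t$. Then $u$ is strong on the closed segment from $t'$ to $t$, and $\|u(t')-u(t_0)\|_{\Hc}\le\vare$. By Strichartz and Lemma \ref{local}(i), $\|u(t)-S(t-t')u(t')\|_{\Hc}\le C\vare$. Hence $\|u(t)-u(t_0)\|_{\Hc}\le C\vare$ on all of $I$.

If $C\vare<\vare_1$, then Lemma \ref{osc}, applied in both time directions, shows that $t_0\in\Omega$. This is a contradiction. Thus $\Sigma$ is empty and $u$ is strong. Uniqueness follows from Lemma \ref{local}.
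\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{s7}
We may assume $2<q\le3$, so that $\dot B^{1/2}_{2,q}\subset L^3$. We construct a singular standing wave, and compare it with a more regular solution having the same initial value.

\subsubsection*{A singular standing wave}
A radial function $Q=Y(r)/r$ solves $-\Delta Q+Q=Q^3$ for $r>0$ if $Y''=Y-Y^3/r^2$. For large $r$, solve
\[
Y(r)=\tfrac14e^{-r}-\int_r^\infty\sinh(r'-r)\,Y(r')^3\,\frac{dr'}{r'^2}
\]
by contraction, and continue the solution inward. As long as $Y$ stays positive, we have $Y\le\frac14$. In the variable $s=-\log r$, the function $z=Y_s/Y$ satisfies
\[
z_s=-z-z^2-Y^2+e^{-2s},
\]
and $z>0$ for large $r$. The right-hand side is positive at $z=-\frac14$, so $z>-\frac14$ throughout. Hence $Y$ exists and is positive for all $r>0$, and $Y\gtrsim r^{1/4}$ for $r\le1$. In particular $Q\notin L^5$.

The same equation shows that $z$ is bounded for $s\ge0$. Thus $m=Y+Y_s$ is comparable to $Y$ there, and $m_s=-Y^3+e^{-2s}Y\le-cm^3+e^{-2s}$. By comparison, $m\lesssim(1+s)^{-1/2}$. Consequently
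\[
|Q|+r|\nabla Q|\lesssim r^{-1}(1+|\log r|)^{-1/2}\qquad(r\le1),
\]
while $Q$ and $\nabla Q$ decay exponentially at infinity. It follows that $Q\in L^2\cap L^3$, and that $\|d_yQ\|_2^2\lesssim|y|/\log(1/|y|)$ for small $y$. Since $q>2$, this gives $Q\in\dot B^{1/2}_{2,q}$. The flux $r^2Q'=-m$ tends to zero as $r\to0$, so the elliptic equation holds in distributions on $\R^3$. Therefore $e^{it}Q$ solves \eqref{nls}.

\subsubsection*{A second solution}
We use the local theory in Besov spaces, which goes back to Planchon \cite{Pl}, and include the short argument. On $[0,T]$, put
\[
\|u\|_{\mathcal Z}=\bigl\||y|^{-1/2}\|d_yu\|_{L^\infty L^2\cap L^{10/3}_{t,x}}\bigr\|_{L^q(dy/|y|^3)} .
\]
The dyadic sequences $N^{1/2}\|P_Nu\|_{L^{10/3}_{t,x}}$ and $N^{-1}\|P_Nu\|_{L^\infty_{t,x}}$ are $O(\|u\|_{\mathcal Z})$ in $\ell^q$. Since $(L^{10/3},L^\infty)_{1/3,q}=L^{5,q}\subset L^5$, we have $\|u\|_{L^5_{t,x}}\lesssim\|u\|_{\mathcal Z}$. The Strichartz estimates give
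\[
\|S(t)Q\|_{\mathcal Z}\le C_Q,\qquad\Bigl\|\int_0^tS(t-s)F(u(s))\,ds\Bigr\|_{\mathcal Z}\lesssim\|u\|_{L^5_{t,x}}^2\|u\|_{\mathcal Z}.
\]
Fix a small $\vare>0$, and take $T$ so small that $\|S(t)Q\|_{L^5_{t,x}}\le\vare$. The Duhamel map is then a contraction, for the $L^{10/3}_{t,x}$-distance, of the set
\[
\{u\in L^{10/3}_{t,x}:\ \|u\|_{\mathcal Z}\le2C_Q,\ \|u\|_{L^5_{t,x}}\le2\vare\}.
\]
Its fixed point $u$ lies in $C_tL^2$, and hence in $C_t\dot B^{1/2}_{2,q}$ by dominated convergence in $y$. It satisfies $u(0)=Q$ and $u\in L^5_{t,x}$, whereas $e^{it}Q\notin L^5_{t,x}$. The two solutions are therefore distinct. \qed

\section{AI disclosure}
This paper, including its proofs, was produced by an AI system. It has not been refereed.

\end{document}
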